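\documentclass{scrartcl}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}
\newcommand{\bbbn}{{\mathbb N}}
\newcommand{\bbbr}{{\mathbb R}}
\newcommand{\bbbc}{{\mathbb C}}
\newcommand{\cone}{{\mathcal N}}
\newcommand{\poly}{{\mathcal P}}
\newcommand{\im}{{\mathrm i}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}{\emph{Proof.}}{\strut\hfill $\Box$\medskip}
\title{Exact width asymptotics for harmonic functions on convex sets
       by Green's formula and cross approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

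\begin{abstract}
\noindent
We determine the exact logarithmic asymptotics of the Kolmogorov widths of
bounded harmonic functions for every pair of nested convex bodies $K$ and $D$
in $\bbbr^d$, $d\geq 3$.
They were previously known for concentric balls and confocal spheroids.

The proof combines Green's formula with Whittaker's integral to represent
harmonic functions by measures on the complex null cone, and then uses cross
approximation to reduce the problem to polynomials on this cone.

The dimension needed to reach an accuracy $\epsilon$ is asymptotically equal
to $\capa(K,D)\log^{d-1}(1/\epsilon)/(d-1)!$, where $\capa(K,D)$ is a
Monge--Amp\`ere capacity.
The same formula gives the optimal rank of the Laplace kernel between a convex
cluster and its farfield.
\end{abstract}

MSC: 41A46, 31B05, 32U20, 65N38.

Keywords: Kolmogorov width, harmonic function, Green's formula,
cross approximation, Monge--Amp\`ere capacity.

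\section{Introduction}

We consider the functions that are harmonic and bounded by one in the interior
of a set $D\subseteq\bbbr^d$, and we want to approximate all of them on a
compact subset $K$ by the elements of a single $k$-dimensional space.
The smallest uniform error that can be achieved is the \emph{Kolmogorov width}
$d_k(K,D)$.
It also governs the accuracy of expansions
\begin{align*}
  g(x,y) := \frac{c_d}{\|x-y\|_2^{d-2}}
  &\approx \sum_{\nu=1}^k a_\nu(x)\, b_\nu(y) &
  &\text{ for } x\in K,\ y\notin D
\end{align*}
of the fundamental solution of $-\Delta$, and therefore the ranks that appear
in multipole methods and ${\mathcal H}^2$-matrices.
Kolmogorov's problem, which originates in the study of the entropy of classes
of analytic functions \cite{KOTI59}, asks in this setting whether there is a
constant $\gamma$ such that
\begin{align}\label{eq:problem}
  \log d_k(K,D) &\sim -\gamma\, k^{1/(d-1)} &
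  &\text{ for } k\to\infty,
\end{align}
and how this constant depends on the geometry.

The known results are of two kinds:
\emph{order estimates} concern only the exponent of $k$, while
\emph{exact asymptotics} also provide the constant.

Order estimates are available in great generality.
Multipole expansions \cite{GRRO97} and the quadrature of Green's formula
\cite{BOGO12,BOCH16} reach an accuracy $\epsilon$ with
${\mathcal O}(\log^{d-1}(1/\epsilon))$ terms.
For equations with measurable coefficients, the exponent $d+1$ of Bebendorf and
Hackbusch \cite{BEHA03} has been reduced to $d$ by Ma \cite{MA23} and recently
to $d-1$ by Hauck, Ma and Peterseim \cite{HAMAPE26}.

Exact asymptotics are well understood for holomorphic functions.
In one variable, the constant is given by the capacity of a condenser
\cite{ER68,WI72}.
In several variables, this role is played by a Monge--Amp\`ere capacity, as
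conjectured by Zakharyuta and proven by combining his work \cite{ZA09} with
that of Nivoche \cite{NI04}, cf.\ also \cite{BANI22}.
Harmonic functions in the plane can be treated by complex analysis, but for
$d\geq 3$ much less is known.
Zakharyuta and Skiba \cite{ZASK00} describe (\ref{eq:problem}) as an old
problem that had been solved only for concentric balls, and they solve it for
confocal spheroids in $\bbbr^3$.
Both cases rely on separation of variables.
We are not aware of a result for a class of sets where this tool is
unavailable, not even for two concentric cubes, cf.\ also the account in
\cite[Section~1.1]{MA23}.

In this paper we prove (\ref{eq:problem}) for \emph{all} pairs of nested convex
bodies in all dimensions $d\geq 3$, without any assumption of smoothness or
symmetry, and we identify the constant:
\begin{equation*}
  \gamma = \left(\frac{(d-1)!}{\capa(K,D)}\right)^{1/(d-1)}.
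\end{equation*}
Here $\capa(K,D)$ is the Monge--Amp\`ere capacity of a condenser in the complex
null cone.
For $d=3$, this condenser is formed by the oriented lines that miss $D$ and
the oriented lines that miss $K$.
The problem for general non-convex sets remains open.

Our starting point is the two-step scheme of B\"orm and Christophersen
\cite{BOCH16}.
They use Green's formula to write the kernel as a superposition of sources
placed around a cluster, and then let cross approximation select the few terms
that are really needed.
We turn this scheme into a proof.
In the first step, we decompose each source further by Whittaker's integral
\cite{WH03}.
This moves the sources to a complex variety of dimension $d-1$, where
pluripotential theory is available.
In the second step, cross approximation transfers upper \emph{and} lower bounds
between the different representations, and it loses only powers of $k$.

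Several ingredients are classical.
Our transform is a Fantappi\`e transform (cf.\ \cite{ANPASI04} for the duality
of Martineau and Aizenberg), restricted to the characteristic variety in the
spirit of Ehrenpreis \cite{EH70}.
The relation of harmonic functions to the null cone and to the space of lines
is discussed in \cite{MO98,HI82}.
The cone is singular, so we do not quote the theorem of Zakharyuta and Nivoche.
We derive what we need from the volume asymptotics of Berman and Boucksom
\cite{BEBO10}, using the truncation of norms that also appears in the work of
Chen and Maclean \cite{CHMA15}.

\section{Widths and cross approximation}

Throughout the paper we let $d\geq 3$ and $n:=d-1$.
A \emph{convex body} is a compact convex set $B\subseteq\bbbr^d$ whose interior
$B^\circ$ contains the origin.
Since widths are invariant under translations, the position of the origin is
no restriction.
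We call $(K,D)$ a \emph{convex pair} if $K$ and $D$ are convex bodies with
$K\subseteq D^\circ$.

The letters $C$ and $c$ denote positive constants.
They may depend on the bodies and on a dilation factor $\lambda>1$, but not on
ranks, polynomial degrees or the functions being approximated.

\begin{definition}[Width]
Let $(K,D)$ be a convex pair, and let ${\mathcal U}_D$ denote the set of
harmonic functions $u:D^\circ\to[-1,1]$.
The \emph{$k$-th width} is
\begin{equation*}
  d_k(K,D) := \inf_{\dim W\leq k}\ \sup_{u\in{\mathcal U}_D}\ \inf_{v\in W}
              \|u-v\|_{\infty,K},
\end{equation*}
where $W$ ranges over the subspaces of $C(K,\bbbr)$.
We call ${\mathcal F}_D:=\bbbr^d\setminus D^\circ$ the \emph{farfield}.
\end{definition}

\begin{definition}[Degenerate approximation]
For a bounded function $f:X\times Y\to\bbbc$, we let
\begin{equation*}
  e_k(f) := \inf\ \sup_{x\in X,\,y\in Y}
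     \Bigl| f(x,y) - \sum_{\nu=1}^k a_\nu(x)\, b_\nu(y) \Bigr|,
\end{equation*}
where the infimum is taken over arbitrary functions $a_\nu:X\to\bbbc$ and
$b_\nu:Y\to\bbbc$.
\end{definition}

We will have to integrate approximations, and we will have to replace complex
approximations by real ones without doubling the rank.
Both is made possible by the following result from \cite{SC10,GOTY11}.

\begin{lemma}[Cross approximation]
\label{le:cross}
Let $X$ and $Y$ be compact, let $f\in C(X\times Y)$ and $k\in\bbbn$.
There are $\ell\leq k$ and pivots $x_1,\ldots,x_\ell\in X$ and
$y_1,\ldots,y_\ell\in Y$ such that $S:=(f(x_\mu,y_\nu))_{\mu,\nu}$ is
invertible and
\begin{equation*}
  \tilde f(x,y) := \sum_{\nu,\mu=1}^\ell
       f(x,y_\nu)\, (S^{-1})_{\nu\mu}\, f(x_\mu,y)
\end{equation*}
satisfies $\|f-\tilde f\|_\infty \leq (k+1)^2 e_k(f)$.
\end{lemma}
\begin{proof}
We take the largest $\ell\leq k$ for which $S$ can be invertible, and choose
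pivots that maximize $|\det S|$.
Let $A$ be the matrix obtained by adding $x$ and $y$ to the pivots.
The error $r:=f(x,y)-\tilde f(x,y)$ is a Schur complement and equals
$\det A/\det S$.
If $r\neq 0$, we must have $\ell=k$, and by Cramer's rule all entries of
$A^{-1}$ are bounded by $1/|r|$.

Any $k$-term approximation with error $\epsilon$ yields a matrix $R$ with
entries bounded by $\epsilon$ such that $A-R$ is singular.
This implies $1\leq\|A^{-1}\|_2\|R\|_2\leq(k+1)^2\epsilon/|r|$.
\end{proof}

The function $\tilde f$ is continuous, and it is real if $f$ is real.
The restrictions of ${\mathcal U}_D$ to $K$ form a compact subset of $C(K)$,
so we can apply the lemma to the evaluation kernel $h(x,u):=u(x)$ on the
product of $K$ and this set.
We obtain
\begin{equation}\label{eq:width_kernel}
  d_k(K,D) \leq (k+1)^2 e_k(h).
\end{equation}
The lemma also applies to $g|_{K\times{\mathcal F}_D}$ if we add the point at
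infinity, where $g$ vanishes, to the farfield.

\section{Representation formula and null cone}

We use Green's formula with a cut-off function.
This amounts to averaging over a family of auxiliary surfaces and avoids
dipoles.

\begin{lemma}[Green's formula]
\label{le:green}
Let $B$ be a convex body and $\lambda>1$.
For every bounded harmonic function $u:(\lambda B)^\circ\to\bbbc$, there is a
continuous function $f$ with compact support in $\bbbr^d\setminus B$ such that
$\|f\|_{L^1}\leq C\|u\|_\infty$ and
\begin{align*}
  u(x) &= \int g(x,y) f(y)\,dy &
  &\text{ for all } x\in B.
\end{align*}
If $u$ is real, so is $f$.
\end{lemma}
\begin{proof}
We fix a real function $\chi\in C_c^\infty((\lambda B)^\circ)$ that equals one
in a neighbourhood of $B$, and let
$f:=-\Delta(\chi u)=-2\nabla\chi\cdot\nabla u-u\Delta\chi$.
Green's formula for $\chi u$ has no boundary terms and yields the equation.
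The bound follows from the interior gradient estimate for harmonic functions.
\end{proof}

We write $w\cdot x:=\sum_j w_jx_j$, without conjugation, and introduce the
\emph{null cone}
\begin{equation*}
  \cone := \{ w\in\bbbc^d\ :\ w\cdot w=0 \}.
\end{equation*}
Away from its vertex $0$, it is a complex manifold of dimension $n$.
A vector belongs to $\cone$ if and only if its real and imaginary parts are
orthogonal and of equal length.
For $w\in\cone$, every holomorphic function of $w\cdot x$ is harmonic with
respect to $x$.
This holds in particular for the kernel
\begin{equation*}
  \Phi(x,w) := (1-w\cdot x)^{2-d}.
\end{equation*}

\begin{lemma}[Whittaker's formula]
\label{le:whittaker}
Let $\theta\in\bbbr^d$ be a unit vector, and let $d\xi$ denote the invariant
probability measure on the unit sphere $S_\theta$ of $\theta^\perp$.
We have
\begin{align*}
  \|z\|_2^{2-d} &= \int_{S_\theta} \bigl((\theta+\im\xi)\cdot z\bigr)^{2-d}\,d\xi &
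  &\text{ for all } z\in\bbbr^d \text{ with } \theta\cdot z>0.
\end{align*}
\end{lemma}
\begin{proof}
Due to $\theta+\im\xi\in\cone$, both sides are harmonic in the half-space.
They are invariant under the orthogonal maps that fix $\theta$, and they
coincide on the axis.
The expansion of their difference around a point of the axis therefore
consists of zonal harmonics that vanish on the axis, and such harmonics are
zero.
\end{proof}

The kernel $\Phi(\cdot,w)$ is singular on $\{x\in\bbbr^d : w\cdot x=1\}$.
For $w\neq 0$, this is an affine subspace of codimension two.
We need a description of the subspaces that miss a given body.

\begin{definition}[Dual set]
For a convex body $B$ and $w\in\cone$, we let
\begin{align*}
  \rho_B(w) &:= \max\{ s\geq 0\ :\ s=w\cdot x \text{ for some } x\in B \}, &
  B^* &:= \{ w\in\cone\ :\ \rho_B(w)\leq 1 \}.
\end{align*}
We call $B^*$ the \emph{dual set} of $B$.
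\end{definition}

Assume that $B$ lies between the balls of radii $r$ and $R$ around the origin.
Then the planar convex set $\{w\cdot x : x\in B\}$ lies between the discs of
radii $r\|w\|_2/\sqrt2$ and $R\|w\|_2/\sqrt2$, and it depends continuously on
$w$.
Hence $\rho_B$ is continuous, and we have
\begin{align}\label{eq:rho}
  r\|w\|_2 &\leq \sqrt2\,\rho_B(w) \leq R\|w\|_2, &
  \rho_B(sw) &= \rho_{sB}(w) = s\rho_B(w) \quad\text{ for all } s>0.
\end{align}
In particular, $B^*$ is a compact neighbourhood of the vertex with the boundary
$\partial B^*=\{\rho_B=1\}$, and $(\lambda B)^*=\lambda^{-1}B^*$.
By convexity, $\rho_B(w)<1$ holds if and only if $w\cdot x\neq 1$ for all
$x\in B$.
For a convex pair $(K,D)$, we have $\rho_K<1$ on $D^*$, so $\Phi$ is continuous
on $K\times D^*$.

\begin{lemma}[Representation]
\label{le:representation}
Let $B$ be a convex body and $\lambda>1$.
For every bounded harmonic function $u:(\lambda B)^\circ\to\bbbc$, there is a
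complex measure $\beta$ on $B^*$ of total variation
$\|\beta\|\leq C\|u\|_\infty$ such that
\begin{align*}
  u(x) &= \int_{B^*} \Phi(x,w)\,d\beta(w) &
  &\text{ for all } x\in B^\circ.
\end{align*}
\end{lemma}
\begin{proof}
For $y\notin B$, let $\theta=\theta(y)$ be the unit vector pointing to $y$ from
the nearest point of $B$.
It depends continuously on $y$ and satisfies $\theta\cdot(y-x)>0$ for all
$x\in B$.
In particular, we have $\theta\cdot y>r$ with $r$ as in (\ref{eq:rho}).
For $\xi\in S_\theta$, we define
\begin{align*}
  q(y,\xi) &:= (\theta+\im\xi)\cdot y, &
  w(y,\xi) &:= (\theta+\im\xi)/q(y,\xi) \in\cone.
\end{align*}
We have $|q|>r$, and $1-w\cdot x=(\theta+\im\xi)\cdot(y-x)/q$ does not vanish
for $x\in B$, so $w\in B^*$.
Lemma~\ref{le:whittaker} yields
\begin{equation*}
  g(x,y) = c_d \int_{S_\theta} q(y,\xi)^{2-d}\, \Phi(x,w(y,\xi))\,d\xi.
\end{equation*}
We insert this equation into Lemma~\ref{le:green} and let $\beta$ be the image
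of the measure $c_d f(y)\, q(y,\xi)^{2-d}\,d\xi\,dy$ under the map $w$.
\end{proof}

In order to obtain lower bounds, we also require a representation in the
opposite direction.
Let $\poly_m$ denote the space of restrictions to $\cone$ of complex
polynomials of degree at most $m$.
Its dimension is
\begin{equation}\label{eq:dimension}
  N_m = \binom{m+d}{d}-\binom{m+d-2}{d} \sim \frac{2m^n}{n!}.
\end{equation}
We denote the maximum norm on a dual set $B^*$ by $\|\cdot\|_{B^*}$.

\begin{lemma}[Inverse representation]
\label{le:inverse}
Let $K$ be a convex body and $\lambda>1$.
For every $m\in\bbbn$ and $F\in\poly_m$, there is a complex measure $\beta$ on
$\lambda K$ such that $\|\beta\|\leq C\|F\|_{K^*}$ and
\begin{align*}
  F(w) &= \int_{\lambda K} \Phi(x,w)\,d\beta(x) &
  &\text{ for all } w\in\cone \text{ with } \rho_{\lambda K}(w)<1.
\end{align*}
\end{lemma}
\begin{proof}
For every multiindex $\alpha$, the derivative $\partial_x^\alpha\Phi(0,w)$
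equals $w^\alpha$ up to a non-zero constant factor.
We can therefore find a linear combination $T$ of derivatives at the origin
with $T\Phi(\cdot,w)=F(w)$ for all $w\in\cone$.

Let $u$ be harmonic in a neighbourhood of $\lambda K$.
We apply Lemma~\ref{le:representation} with $B=K$, denote the resulting measure
by $\beta_u$, and differentiate under the integral to get
\begin{equation*}
  |Tu| = \Bigl| \int_{K^*} F(w)\,d\beta_u(w) \Bigr|
  \leq C \|F\|_{K^*} \|u\|_{\infty,\lambda K}.
\end{equation*}
By the theorems of Hahn--Banach and Riesz, $T$ is represented on these
functions by a measure $\beta$ on $\lambda K$ with the required bound.
It remains to choose $u=\Phi(\cdot,w)$.
\end{proof}

Since $\Phi$ depends only on the scalar $w\cdot x$, it is easily approximated
by polynomials.

\begin{lemma}[Polynomial approximation]
\label{le:polynomial}
Let $K$ be a convex body and $\lambda>1$.
The compact set $Z:=\{w\cdot x : x\in\lambda^{-1}K,\ w\in K^*\}$ has a
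connected complement in $\bbbc$ and does not contain $1$.
There are polynomials $p_m$ of degree at most $m$ with
\begin{align*}
  |\Phi(x,w)-p_m(w\cdot x)| &\leq Ce^{-cm} &
  &\text{ for all } x\in\lambda^{-1}K,\ w\in K^*,\ m\in\bbbn.
\end{align*}
\end{lemma}
\begin{proof}
The set $Z$ is star-shaped with respect to zero, so its complement is
connected.
We have $1\notin Z$ because $\rho_{\lambda^{-1}K}\leq 1/\lambda$ on $K^*$.
Hence $(1-\zeta)^{2-d}$ is holomorphic in a neighbourhood of $Z$, and the
Bernstein--Walsh theorem \cite[Section~6.3]{RA95} states that it can be
approximated on $Z$ by polynomials at a geometric rate.
\end{proof}

\section{Capacity}

A convex pair $(K,D)$ gives rise to a condenser in the null cone, consisting
of the open set
\begin{equation*}
  \Omega := \{ w\in\cone\ :\ \rho_K(w)<1 \}
\end{equation*}
and its compact subset $D^*$.
We use the normalization $dd^c=\frac{\im}{\pi}\partial\bar\partial$.

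\begin{definition}[Capacity]
\label{de:capacity}
Let ${\mathcal V}(K,D)$ denote the set of functions $v:\Omega\to[-1,0]$ that
are plurisubharmonic in $\Omega\setminus\{0\}$ and equal to $-1$ on $D^*$.
The \emph{extremal function} and the \emph{capacity} of the pair are
\begin{align*}
  \omega(w) &:= \sup\{ v(w)\ :\ v\in{\mathcal V}(K,D) \}, &
  \capa(K,D) &:= \int_{\Omega\setminus\{0\}} (dd^c\omega)^n.
\end{align*}
\end{definition}

All of these functions are constant near the vertex, so its singularity plays
no role.
The next lemma shows that $\omega$ is plurisubharmonic, so that the capacity
is well-defined.

\begin{lemma}[Extremal function]
\label{le:extremal}
Let $(K,D_0)$ be a convex pair.
There is a constant $C_{\rm ex}$ such that, for every convex body
$D\supseteq D_0$, the extremal function $\omega$ of $(K,D)$ belongs to
${\mathcal V}(K,D)$ and satisfies
\begin{align*}
  \omega(w) &\leq \omega(\lambda w) \leq \omega(w)+C_{\rm ex}\sqrt{\lambda-1} &
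  &\text{ for all } \lambda\geq 1,\ w\in\lambda^{-1}\Omega.
\end{align*}
\end{lemma}
\begin{proof}
cf.\ Appendix~\ref{se:appendix}.
\end{proof}

We rely on two standard facts from the theory of Bedford and Taylor
\cite{BETA82}.
The Monge--Amp\`ere measure of an upper envelope vanishes where no constraint
is imposed, so $(dd^c\omega)^n$ is supported in $\partial D^*$ and the capacity
is finite.
If bounded plurisubharmonic functions converge uniformly, their
Monge--Amp\`ere measures converge weakly.
If these measures are supported in a common compact set, their masses converge
as well.

\begin{lemma}[Dilations]
\label{le:dilation}
We have $\capa(sK,D)=\capa(K,s^{-1}D)$, and this quantity depends continuously
on $s>0$ as long as $sK\subseteq D^\circ$.
\end{lemma}
\begin{proof}
cf.\ Appendix~\ref{se:appendix}.
\end{proof}

\section{Polynomials on the null cone}

We now compare the norms $\|\cdot\|_{K^*}$ and $\|\cdot\|_{D^*}$ on $\poly_m$
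for a fixed convex pair.
Auerbach bases provide us with norms $|\cdot|_K$ and $|\cdot|_D$ that are
induced by inner products and satisfy
\begin{align}\label{eq:hermitian}
  N_m^{-1/2}|F|_B &\leq \|F\|_{B^*} \leq N_m^{1/2}|F|_B &
  &\text{ for all } F\in\poly_m,\ B\in\{K,D\}.
\end{align}
Any norms with these properties can be used.
We choose a basis $F_1,\ldots,F_{N_m}$ that is orthonormal for $|\cdot|_K$ and
orthogonal for $|\cdot|_D$, ordered such that the numbers $s_{m,j}:=|F_j|_D$
are non-increasing.
For $j>N_m$, we let $s_{m,j}:=0$.

Our goal is to count the large values $s_{m,j}$.
The tool is the following result.

\begin{theorem}[Volumes of unit balls]
\label{th:volumes}
Let $L$ be a big line bundle on a compact complex manifold $M$ of dimension
$n$, and let $\Sigma\subseteq M$ be compact and non-pluripolar.
For a continuous weight $\phi$ on $L|_\Sigma$, let ${\mathcal B}_m(\phi)$ be
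the unit ball of $H^0(M,mL)$ for the norm $\sup_\Sigma|F|e^{-m\phi}$.
Let $V_\phi$ be the upper semicontinuous regularization of the supremum of all
plurisubharmonic weights that are bounded by $\phi$ on $\Sigma$.

Then the non-pluripolar product $\mu_\phi:=\vol(L)^{-1}(dd^cV_\phi)^n$ is a
probability measure on $\Sigma$, and there is a functional ${\mathcal E}$ with
\begin{gather*}
  \lim_{m\to\infty} \frac{1}{2m\dim H^0(M,mL)}
     \log\frac{\vol{\mathcal B}_m(\phi)}{\vol{\mathcal B}_m(\phi')}
  = {\mathcal E}(\phi)-{\mathcal E}(\phi'),\\
  \frac{d}{ds}{\mathcal E}(\phi+s\chi)\Big|_{s=0} = \int_\Sigma \chi\,d\mu_\phi
\end{gather*}
for all continuous weights $\phi,\phi'$ and all $\chi\in C(\Sigma,\bbbr)$.
\end{theorem}
\begin{proof}
cf.\ \cite[Theorems~A and B]{BEBO10}.
\end{proof}

We let $M$ be the blow-up at the vertex of the projective closure of $\cone$,
and $L$ the pull-back of the hyperplane bundle.
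The closure is a normal quadric hypersurface, and the vertex is its only
singular point.
Hence $M$ is smooth, $L$ is big with $\vol(L)=2$, and $H^0(M,mL)=\poly_m$.
Plurisubharmonic weights on $L$ correspond to plurisubharmonic functions $v$ on
the preimage of $\cone$ with $v(w)\leq\log^+\|w\|_2+{\mathcal O}(1)$.
We identify subsets of $\cone$ with their preimages in $M$.

For $\tau\geq 0$, we use
\begin{align*}
  \Sigma &:= D^*\cup\partial K^*, &
  \phi_\tau &:= \begin{cases}
     -\tau &\text{ on } D^*,\\
     0 &\text{ on } \partial K^*.
  \end{cases}
\end{align*}
The set $\Sigma$ has interior points and is therefore non-pluripolar.
The weight is continuous, since the two parts of $\Sigma$ are disjoint and
compact.
The maximum principle on the complex lines through the vertex shows that
${\mathcal B}_m(\phi_\tau)$ is the unit ball of the norm
\begin{equation}\label{eq:truncated}
  \max\{ \|F\|_{K^*},\ e^{m\tau}\|F\|_{D^*} \}.
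\end{equation}
We abbreviate $V_\tau:=V_{\phi_\tau}$ and define, for $\tau>0$,
\begin{equation*}
  \kappa_\tau := \tau^{-n} \int_{D^*} (dd^cV_\tau)^n.
\end{equation*}
If $\tau$ is small, the global envelope $V_\tau$ is close to a multiple of the
local envelope $\omega$.

\begin{lemma}[Small weights]
\label{le:small}
We have $\kappa_\tau\to\capa(K,D)$ for $\tau\to 0$.
\end{lemma}
\begin{proof}
Let $v$ be one of the functions in the supremum defining $V_\tau$.
The maximum principle on the lines through the vertex yields $v\leq 0$ in
$\Omega$, so $\max\{v/\tau,-1\}$ belongs to ${\mathcal V}(K,D)$.
Since $\omega$ is upper semicontinuous, we conclude $V_\tau\leq\tau\omega$ in
$\Omega$.

For a lower bound, we fix $\lambda>1$ and take the set $Z$ of
Lemma~\ref{le:polynomial}.
By Runge's theorem, there is a polynomial $p$ with $|p|\leq 1$ on $Z$ and
$|p(1)|>1$.
The function
\begin{equation*}
  \psi(w) := \frac{1}{\deg p} \max_{x\in\lambda^{-1}K} \log^+|p(w\cdot x)|
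\end{equation*}
is continuous and plurisubharmonic, is bounded by
$\log^+\|w\|_2+{\mathcal O}(1)$, and vanishes on $K^*$.
If $\rho_K(w)\geq\lambda$, there is an $x\in\lambda^{-1}K$ with $w\cdot x=1$,
and therefore $\psi(w)\geq\tau_\lambda:=\log|p(1)|/\deg p>0$.

Let $0<\tau\leq\tau_\lambda$ and
\begin{equation*}
  v(w) := \begin{cases}
    \max\{ \tau\omega(\lambda^{-2}w),\ \psi(w)-\tau \}
      &\text{ if } \rho_K(w)<\lambda^2,\\
    \psi(w)-\tau &\text{ if } \rho_K(w)>\lambda.
  \end{cases}
\end{equation*}
Both definitions agree where both apply, since $\psi-\tau\geq 0$ there.
We have $v=-\tau$ on $D^*$ and $v\leq 0$ on $\partial K^*$, so $v$ takes part
in the supremum defining $V_\tau$.
Lemma~\ref{le:extremal} yields
\begin{align*}
  \omega - C_{\rm ex}\sqrt{\lambda^2-1} &\leq V_\tau/\tau \leq \omega &
  &\text{ in } \Omega.
\end{align*}
Since $\lambda>1$ is arbitrary, $V_\tau/\tau$ converges uniformly to $\omega$.

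The measure $(dd^cV_\tau)^n$ is supported in $\Sigma$, and $V_\tau=-\tau$ holds
on $D^*$.
Its restriction to $\Omega$ is therefore supported in the fixed compact set
$\partial D^*$, and the masses converge.
\end{proof}

\begin{lemma}[Counting]
\label{le:counting}
For every $\tau>0$, we have
\begin{equation}\label{eq:counting}
  \lim_{m\to\infty} \frac{n!}{(m\tau)^n}\,
     \#\{ j\ :\ s_{m,j}\geq e^{-m\tau} \} = \kappa_\tau.
\end{equation}
Moreover, $\capa(K,D)>0$ holds.
\end{lemma}
\begin{proof}
Due to (\ref{eq:hermitian}), the norm (\ref{eq:truncated}) of
$F=\sum_j c_jF_j$ differs by a factor of at most $\sqrt{2N_m}$ from
\begin{equation*}
  \Bigl( \sum_j |c_j|^2 \max\{1,e^{m\tau}s_{m,j}\}^2 \Bigr)^{1/2}.
\end{equation*}
The real dimension of $\poly_m$ is $2N_m$, so we find
\begin{equation*}
  \log\frac{\vol{\mathcal B}_m(\phi_0)}{\vol{\mathcal B}_m(\phi_\tau)}
  = 2\sum_{j=1}^{N_m} \log^+(e^{m\tau}s_{m,j}) + {\mathcal O}(N_m\log N_m).
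\end{equation*}
By Theorem~\ref{th:volumes}, the functions
\begin{equation}\label{eq:J}
  J_m(\tau) := \frac{1}{mN_m} \sum_{j=1}^{N_m} \log^+(e^{m\tau}s_{m,j})
\end{equation}
converge pointwise to $J(\tau):={\mathcal E}(\phi_0)-{\mathcal E}(\phi_\tau)$,
and $J$ is differentiable with
$J'(\tau)=\mu_{\phi_\tau}(D^*)=\tau^n\kappa_\tau/2$.
Since the functions $J_m$ are convex, their right derivatives converge to
$J'$.
The right derivative of $J_m$ is $\#\{j : s_{m,j}\geq e^{-m\tau}\}/N_m$, and
(\ref{eq:dimension}) yields (\ref{eq:counting}).

Let now $K$ contain the ball of radius $r$, and let $D$ be contained in the
ball of radius $R$.
Due to (\ref{eq:rho}), Bernstein's growth estimate on the lines through the
vertex gives $\|F\|_{K^*}\leq(R/r)^\ell\|F\|_{D^*}$ for all $F\in\poly_\ell$.
The minimax principle implies $s_{m,N_\ell}\geq N_m^{-1}(r/R)^\ell$ for all
$\ell\leq m$.
For $\tau\leq\log(R/r)$, we choose
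$\ell:=\lfloor(m\tau-\log N_m)/\log(R/r)\rfloor$ and obtain
$\kappa_\tau\geq 2/\log^n(R/r)$ from (\ref{eq:counting}).
By Lemma~\ref{le:small}, the capacity satisfies the same bound.
\end{proof}

\section{Convergence of the widths}

The link between polynomials and harmonic functions is provided by the
quantities
\begin{equation*}
  \sigma_k(K,D) := e_k(\Phi|_{K\times D^*}).
\end{equation*}
We first compare them to the values $s_{m,j}$ of the pair $(K,D)$.

\begin{lemma}[Polynomials and kernel]
\label{le:compare_poly}
Let $\lambda>1$ satisfy $\lambda K\subseteq D^\circ$.
For all $k,m\in\bbbn$, we have
\begin{subequations}
\begin{align}
  \sigma_k(\lambda^{-1}K,D) &\leq CN_m s_{m,k+1} + Ce^{-cm},
     \label{eq:upper}\\
  s_{m,k+1} &\leq CN_m (k+1)^2 \sigma_k(\lambda K,D).
     \label{eq:lower}
\end{align}
\end{subequations}
\end{lemma}
\begin{proof}
Let $x\in\lambda^{-1}K$.
By Lemma~\ref{le:polynomial}, the polynomial $F(w):=p_m(w\cdot x)$ approximates
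$\Phi(x,\cdot)$ on $K^*\supseteq D^*$ up to $Ce^{-cm}$, and it satisfies
$\|F\|_{K^*}\leq C$.
If we keep only the first $k$ terms of its expansion in the basis $(F_j)_j$,
the additional error on $D^*$ is at most $N_ms_{m,k+1}\|F\|_{K^*}$ due to
(\ref{eq:hermitian}).
This proves (\ref{eq:upper}).

For (\ref{eq:lower}), we may assume $k<N_m$.
Lemma~\ref{le:cross} yields $\ell\leq k$ pivots $w_\nu\in D^*$ and functions
$b_\nu$ with
\begin{align*}
  \Bigl| \Phi(x,w) - \sum_{\nu=1}^\ell \Phi(x,w_\nu)\, b_\nu(w) \Bigr|
  &\leq (k+1)^2\sigma_k(\lambda K,D) &
  &\text{ for all } x\in\lambda K,\ w\in D^*.
\end{align*}
There is a polynomial $F\neq 0$ in the span of $F_1,\ldots,F_{k+1}$ that
vanishes in all pivots $w_\nu$.
We integrate with respect to the measure provided for $F$ by
Lemma~\ref{le:inverse}.
The sum disappears, and we are left with
\begin{equation*}
  \|F\|_{D^*} \leq C(k+1)^2\sigma_k(\lambda K,D)\,\|F\|_{K^*}.
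\end{equation*}
On the other hand, $|F|_D\geq s_{m,k+1}|F|_K$ and (\ref{eq:hermitian}) imply
$\|F\|_{D^*}\geq N_m^{-1}s_{m,k+1}\|F\|_{K^*}$.
\end{proof}

Next we return to harmonic functions.
Applied to a representation formula, cross approximation acts as a quadrature
rule whose nodes are the pivots.

\begin{lemma}[Kernels and widths]
\label{le:compare_width}
Let $\lambda>1$ satisfy $\lambda K\subseteq D^\circ$.
For all $k\in\bbbn$, we have
\begin{subequations}
\begin{gather}
  c\,\sigma_k(K,\lambda D) \leq d_k(K,D)
     \leq C(k+1)^4 \sigma_k(K,\lambda^{-1}D),\label{eq:width_sigma}\\
  c\,(k+1)^{-2} d_k(K,\lambda D) \leq e_k(g|_{K\times{\mathcal F}_D})
     \leq C\, d_k(K,\lambda^{-1}D).\label{eq:green_width}
\end{gather}
\end{subequations}
\end{lemma}
\begin{proof}
The real and imaginary parts of $\Phi(\cdot,w)$, $w\in(\lambda D)^*$, are
harmonic and uniformly bounded on $D$.
Approximating both in the same real space yields the first estimate of
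(\ref{eq:width_sigma}).

For the second one, we let $B:=\lambda^{-1}D$ and represent
$u\in{\mathcal U}_D$ by Lemma~\ref{le:representation}.
Replacing $\Phi$ in the integral by its cross approximation on $K\times B^*$
leads to
\begin{align*}
  \Bigl| u(x) - \sum_{\nu=1}^\ell \Phi(x,w_\nu)\, b_\nu(u) \Bigr|
  &\leq C(k+1)^2\sigma_k(K,B) &
  &\text{ for all } x\in K,
\end{align*}
with $\ell\leq k$ nodes that do not depend on $u$.
This is a bound for $e_k(h)$, and we apply (\ref{eq:width_kernel}).

For the first estimate of (\ref{eq:green_width}), we represent
$u\in{\mathcal U}_{\lambda D}$ by Lemma~\ref{le:green} with $B=D$ and replace
$g$ by its cross approximation on $K\times{\mathcal F}_D$, which is real.
The second estimate holds because the functions $g(\cdot,y)$,
$y\in{\mathcal F}_D$, are harmonic and uniformly bounded on $\lambda^{-1}D$.
\end{proof}

Every comparison costs only a power of $k$ and an arbitrarily small dilation.
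Neither affects the limit we are looking for.

\begin{theorem}[Width asymptotics]
\label{th:main}
Let $d\geq 3$, and let $(K,D)$ be a convex pair in $\bbbr^d$.
We have $0<\capa(K,D)<\infty$ and
\begin{equation*}
  \lim_{k\to\infty} \frac{-\log d_k(K,D)}{k^{1/(d-1)}}
  = \lim_{k\to\infty} \frac{-\log e_k(g|_{K\times{\mathcal F}_D})}{k^{1/(d-1)}}
  = \left(\frac{(d-1)!}{\capa(K,D)}\right)^{1/(d-1)}.
\end{equation*}
\end{theorem}
\begin{proof}
We let $\kappa:=\capa(K,D)$, which is finite and, by Lemma~\ref{le:counting},
positive.
We denote the right-hand side by $\gamma(K,D)=(n!/\kappa)^{1/n}$.

Let $\lambda>1$ with $\lambda K\subseteq D^\circ$, and let
$\delta\in(0,\kappa)$.
By Lemma~\ref{le:small}, we can fix $\tau>0$ such that
$|\kappa_\tau-\kappa|<\delta$ and $\tau$ does not exceed the constant $c$ of
(\ref{eq:upper}).
For $k\in\bbbn$, we define
\begin{align*}
  m_- &:= \Bigl\lfloor \frac{1}{\tau}
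            \Bigl(\frac{n!\,k}{\kappa+\delta}\Bigr)^{1/n} \Bigr\rfloor, &
  m_+ &:= \Bigl\lceil \frac{1}{\tau}
            \Bigl(\frac{n!\,k}{\kappa-\delta}\Bigr)^{1/n} \Bigr\rceil.
\end{align*}
If $k$ is large, (\ref{eq:counting}) shows that the number of indices $j$ with
$s_{m,j}\geq e^{-m\tau}$ is at most $k$ for $m=m_-$ and greater than $k$ for
$m=m_+$.
This means
\begin{align*}
  s_{m_-,k+1} &< e^{-m_-\tau}, &
  s_{m_+,k+1} &\geq e^{-m_+\tau}.
\end{align*}
We insert these bounds into (\ref{eq:upper}) and (\ref{eq:lower}), observe
$\log N_{m_\pm}={\mathcal O}(\log k)$, and let first $k\to\infty$ and then
$\delta\to 0$.
The result is
\begin{equation*}
  \limsup_{k\to\infty} \frac{-\log\sigma_k(\lambda K,D)}{k^{1/n}}
  \leq \gamma(K,D)
  \leq \liminf_{k\to\infty} \frac{-\log\sigma_k(\lambda^{-1}K,D)}{k^{1/n}}.
\end{equation*}
This holds for every convex pair.
For $\lambda$ close to one, we may therefore replace $K$ by $\lambda K$ and by
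$\lambda^{-1}K$ to obtain
\begin{equation*}
  \gamma(\lambda K,D)
  \leq \liminf_{k\to\infty} \frac{-\log\sigma_k(K,D)}{k^{1/n}}
  \leq \limsup_{k\to\infty} \frac{-\log\sigma_k(K,D)}{k^{1/n}}
  \leq \gamma(\lambda^{-1}K,D).
\end{equation*}
By Lemma~\ref{le:dilation}, both bounds tend to $\gamma(K,D)$ for
$\lambda\to 1$.
We have proven that $-k^{-1/n}\log\sigma_k(K,D)$ converges to $\gamma(K,D)$ for
every convex pair.

Now (\ref{eq:width_sigma}) shows that all accumulation points of
$-k^{-1/n}\log d_k(K,D)$ lie between $\gamma(K,\lambda^{-1}D)$ and
$\gamma(K,\lambda D)$.
Using Lemma~\ref{le:dilation} again, we obtain the first limit.
The second one follows from (\ref{eq:green_width}) by the same argument.
\end{proof}

In particular, the capacity does not depend on the choice of the origin, it
increases with $K$, and it decreases with $D$.

\begin{remark}[Optimal rank]
The smallest rank that allows us to approximate $g$ on $K\times{\mathcal F}_D$
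up to an error of $\epsilon$ is
\begin{equation}\label{eq:rank}
  (1+o(1))\, \frac{\capa(K,D)}{(d-1)!}\, \log^{d-1}(1/\epsilon)
  \qquad\text{ for } \epsilon\to 0.
\end{equation}
By Lemma~\ref{le:cross}, cross approximation with pivots of maximal volume
attains this bound, including the constant.
Since $\det S$ is harmonic with respect to each pivot, the pivots can be chosen
on $\partial K$ and $\partial D$.
We make no claim about the cost of finding them.
\end{remark}

\section{Consequences and examples}

Kolmogorov's question was originally stated for the $\epsilon$-entropy.
We let $H_\epsilon(K,D)$ denote the natural logarithm of the smallest number of
balls of radius $\epsilon$ in $C(K,\bbbr)$ that cover ${\mathcal U}_D|_K$.

\begin{corollary}[Entropy]
\label{co:entropy}
For every convex pair, we have
\begin{equation*}
  \lim_{\epsilon\to 0}  \frac{H_\epsilon(K,D)}{\log^d(1/\epsilon)} = \frac{\capa(K,D)}{d!}.
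\end{equation*}
\end{corollary}
\begin{proof}
cf.\ Appendix~\ref{se:appendix}.
\end{proof}

\paragraph*{Concentric balls.}\quad
Let $K$ and $D$ be the balls of radii $r<R$ around the origin.
We have $\rho_K(w)=r\|w\|_2/\sqrt2$, and the maximum principle on the lines
through the vertex yields
\begin{equation*}
  \omega = \frac{\max\{\log\rho_K,\ -\log(R/r)\}}{\log(R/r)}.
\end{equation*}
The numerator defines a continuous plurisubharmonic weight on $L$.
Its Monge--Amp\`ere measure has the mass $\vol(L)=2$ and is supported in
$\partial D^*$, so
\begin{equation*}
  \capa(K,D) = \frac{2}{\log^{d-1}(R/r)}.
\end{equation*}
Now (\ref{eq:rank}) is asymptotically the number of solid harmonics of degree
up to $\log(1/\epsilon)/\log(R/r)$, and we recover the classical result.

\paragraph*{Homothetic bodies.}\quad
No shape is more favourable than the ball, i.e., we have
\begin{align}\label{eq:homothetic}
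  \capa(K,\lambda K) &\geq \frac{2}{\log^{d-1}\lambda} &
  &\text{ for all convex bodies } K \text{ and all } \lambda>1.
\end{align}
To see this, we choose $|F|_D:=|F(\cdot/\lambda)|_K$ in (\ref{eq:hermitian}).
Then the $s_{m,j}$ are the singular values of the map
$F\mapsto F(\cdot/\lambda)$ on $\poly_m$.
Its eigenvalues are $\lambda^{-\ell}$, $0\leq\ell\leq m$, with the
multiplicities $N_\ell-N_{\ell-1}$.
By Weyl's majorant theorem \cite[Theorem~II.3.6]{BH97}, the sum (\ref{eq:J})
does not increase if we replace singular values by eigenvalues.
For $\tau\leq\log\lambda$, this gives
\begin{equation*}
  \frac{\tau^{n+1}}{(n+1)\log^n\lambda} \leq J(\tau)
  = \frac12 \int_0^\tau s^n\kappa_s\,ds,
\end{equation*}
and (\ref{eq:homothetic}) follows from Lemma~\ref{le:small} for $\tau\to 0$.

\paragraph*{Bounding boxes.}\quad
The farfield used in \cite{BOCH16} for the cube $K=[-1,1]^3$ is
${\mathcal F}_D$ with $D=3K$.
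By (\ref{eq:rank}), the optimal rank divided by $\log^2(1/\epsilon)$ converges
to $\capa(K,3K)/2$.
We do not know a closed expression for this number.
The estimate (\ref{eq:homothetic}) and a comparison with the balls of radii
$\sqrt3$ and $3$ place it between $1/\log^2 3$ and $4/\log^2 3$.

\paragraph*{Helmholtz equation.}\quad
The first limit of Theorem~\ref{th:main} holds with the same constant for the
real solutions of $\Delta u+\varkappa^2u=0$ with any fixed wave number
$\varkappa>0$.
The Vekua operators \cite[Section~2]{MOHIPE11} are mutually inverse, and they
map harmonic functions on a star-shaped domain to these solutions and back.
They have the form $u(x)+\int_0^1 M(x,t)u(tx)\,dt$ with real kernels $M$ that
are bounded for $x\in D$.
They are therefore bounded in the maximum norms on $K$ and $D^\circ$ and
commute with the restriction to $K$, so they change the widths only by bounded
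factors.

\paragraph*{Non-convex sets.}\quad
If $\Psi$ is a M\"obius transformation without a pole in $D$, the Kelvin
transform shows that the widths of $(K,D)$ and $(\Psi(K),\Psi(D))$ also differ
only by bounded factors.
Hence (\ref{eq:problem}) holds for all such images of convex pairs, which need
not be convex.
Our argument does not cover general pairs, since the proof of
Lemma~\ref{le:representation} separates every exterior point from the body by
a hyperplane.

\appendix
\section{Proofs of technical lemmas}
\label{se:appendix}

\emph{Proof of Lemma~\ref{le:extremal}:}
We estimate $\omega$ near both parts of the boundary and then use the gluing
argument of J.~B.~Walsh \cite{WA68} with dilations in place of translations.

Since $D_0^*$ is a compact subset of $\Omega$, there is an $r_0\in(0,1)$ such
that $\zeta w\in\Omega$ for all $w\in D_0^*$ and all $\zeta\in\bbbc$ with
$|\zeta-1|\leq r_0$.
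Let $v\in{\mathcal V}(K,D)$ and $w\in\partial D^*\subseteq D_0^*$.
The function $z\mapsto 1+v((1+r_0z)w)$ is subharmonic near the closed unit
disc, is bounded by one, and vanishes on $[-1,0]$.
In the slit disc, it is therefore bounded by the harmonic measure
$\frac4\pi\re\arctan\sqrt z$ of the circle.
This yields $v(\lambda w)\leq-1+C_1\sqrt{\lambda-1}$ with
$C_1:=4/(\pi\sqrt{r_0})$ for $1\leq\lambda\leq 1+r_0$.
For larger $\lambda$ with $\lambda w\in\Omega$, the bound is trivial.
We conclude
\begin{align}\label{eq:inner}
  \omega &\leq -1+C_1\sqrt{\max\{\rho_D-1,0\}} &
  &\text{ in } \Omega.
\end{align}
The right-hand side is continuous, so the upper semicontinuous regularization
of $\omega$ equals $-1$ on $D^*$.
It is plurisubharmonic, thus belongs to ${\mathcal V}(K,D)$, and thus coincides
with $\omega$.

For $x\in K$ and $w\in\Omega$, we have $w\cdot x\notin[1,\infty)$.
Hence $\re\sqrt{1-w\cdot x}$ is positive and pluriharmonic with respect to $w$,
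and it has a positive minimum $1/C_2$ on $K\times D_0^*$.
For each $x\in K$, the function $\max\{-1,-C_2\re\sqrt{1-w\cdot x}\}$ belongs
to ${\mathcal V}(K,D)$.
Given $w\in\Omega$, we choose $x$ with $w\cdot x=\rho_K(w)$ and find
\begin{equation}\label{eq:outer}
  \omega(w) \geq -C_2\sqrt{1-\rho_K(w)}.
\end{equation}

Let now $\lambda>1$.
The function $\omega(\cdot/\lambda)$ belongs to ${\mathcal V}(K,D)$, and this
proves the first inequality of the lemma.
For the second one, we let $C_{\rm ex}:=\max\{C_1,\sqrt2\,C_2\}$ and
$\eta:=C_{\rm ex}\sqrt{\lambda-1}$ and define
\begin{equation*}
  v(w) := \begin{cases}
    \max\{ \omega(w),\ \omega(\lambda w)-\eta \}
      &\text{ if } \rho_K(w)<\lambda^{-1},\\
    \omega(w) &\text{ if } \lambda^{-2}<\rho_K(w)<1.
  \end{cases}
\end{equation*}
Due to (\ref{eq:outer}) and $1-\lambda^{-2}\leq 2(\lambda-1)$, we have
$\omega\geq-\eta$ in the second region, so both definitions agree where both
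apply.
Due to (\ref{eq:inner}), we have $v=-1$ on $D^*$.
This implies $v\in{\mathcal V}(K,D)$ and therefore $v\leq\omega$, which is the
required inequality.
\hfill$\Box$

\medskip

\noindent
\emph{Proof of Lemma~\ref{le:dilation}:}
The biholomorphic map $w\mapsto sw$ takes the condenser of $(sK,D)$ to the
condenser of $(K,s^{-1}D)$, so the capacities are equal.

It remains to vary the outer body while $\Omega$ is fixed.
Let $(K,D_0)$ be a convex pair, let $D_1\supseteq D_0$ and $D_2:=\lambda D_1$
with $\lambda\geq 1$, and denote the extremal functions of $(K,D_1)$ and
$(K,D_2)$ by $\omega_1$ and $\omega_2$.
Due to $D_2^*\subseteq D_1^*$, we have $\omega_1\leq\omega_2$.
Due to $D_2^*=\lambda^{-1}D_1^*$, the function $\omega_2(\cdot/\lambda)$
belongs to ${\mathcal V}(K,D_1)$.
Lemma~\ref{le:extremal} yields
\begin{equation*}
  \omega_2 - C_{\rm ex}\sqrt{\lambda-1}
  \leq \omega_2(\cdot/\lambda) \leq \omega_1 \leq \omega_2.
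\end{equation*}
The extremal function of $(K,s^{-1}D)$ therefore depends continuously on $s$
with respect to the maximum norm.
Locally in $s$, the Monge--Amp\`ere measures are supported in a common compact
subset of $\Omega\setminus\{0\}$, so their masses are continuous.
\hfill$\Box$

\medskip

\noindent
\emph{Proof of Corollary~\ref{co:entropy}:}
Let $t:=\log(1/\epsilon)$.
By Theorem~\ref{th:main}, we can choose $k={\mathcal O}(t^n)$ with
$(k+1)^2d_k(K,D)\leq\epsilon^2$.
We have $e_k(h)\leq d_k(K,D)$, and the cross approximation of $h$ is linear
with respect to $u$.
It maps ${\mathcal U}_D|_K$ onto a symmetric convex set ${\mathcal U}'$ that
spans a space $W$ of dimension at most $k$, and it moves no function by more
than $\epsilon^2$.
The widths of both sets differ by at most $\epsilon^2$, and coverings of one
set cover the other if the radius is increased by $\epsilon^2$.

Using Auerbach bases, we replace ${\mathcal U}'$ and the unit ball of $W$ by
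ellipsoids, at the cost of a factor of $\sqrt k$ each.
Let $a_1\geq a_2\geq\ldots$ be the semi-axes of the first ellipsoid relative to
the second.
The $j$-th width of ${\mathcal U}'$ in $C(K,\bbbr)$ lies between $a_{j+1}/k$
and $ka_{j+1}$.
The lower bound uses that the unit ball of a $(j+1)$-dimensional subspace has
the $j$-th width one \cite[Chapter~II]{PI85}.

For radii between $\epsilon/2$ and $2\epsilon$, the entropy of ${\mathcal U}'$
is $\sum_j\log^+(a_j/\epsilon)+{\mathcal O}(k\log k)$:
a grid gives the upper bound, and a comparison of volumes in the span of the
axes with $a_j>\epsilon$ gives the lower bound.
We conclude
\begin{align*}
  H_\epsilon(K,D)
  &= \sum_{j\geq 0} \log^+\frac{d_j(K,D)}{\epsilon} + {\mathcal O}(t^n\log t)\\
  &= \int_0^t \#\{ j\ :\ d_j(K,D)>e^{-s} \}\,ds + {\mathcal O}(t^n\log t).
\end{align*}
By Theorem~\ref{th:main}, the integrand is $(1+o(1))\capa(K,D)s^n/n!$ for
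$s\to\infty$, and the claim follows from $n+1=d$.
\hfill$\Box$

\end{document}
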